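\documentclass[a4paper,leqno,12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bphi}{\boldsymbol{\varphi}}
\newcommand{\bpsi}{\boldsymbol{\psi}}

\title{\large\bf Invariant measures of the KdV hierarchy\\ and reflectionless potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The KdV hierarchy acts on Marchenko's compact space of generalized
reflectionless potentials, which contains the multi-solitons, the
finite-gap potentials, and their limits, the soliton gases.
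We determine all probability measures invariant under this action.
An ergodic one is characterized by its density of states, and every
density with nonnegative Lyapunov exponent occurs.
The measure is recovered from the density by a determinant formula.
As an application, a form of the ergodic hypothesis is proved: for every
potential which has a density of states, the time averages along a
randomly chosen flow of the hierarchy converge in probability to the
invariant measure with that density.
No assumption is made on the spectral type or on the regularity of the
density.
\end{abstract}

\section{Introduction}

Let $\Xi_0$ be the set of reflectionless potentials
$$
 u(x)=-2\Bigl(\frac{d}{dx}\Bigr)^2\log\det\biggl(\delta_{ij}
 +\frac{\sqrt{\beta_i\beta_j}\,e^{-(\eta_i+\eta_j)x}}{\eta_i+\eta_j}
 \biggr)_{1\le i,j\le n}
$$
with $n\ge0$, $0<\eta_1<\dots<\eta_n\le1$ and $\beta_j>0$.
Let $\Xi$ be its closure under uniform convergence on compacts.
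The bound $1$ is only a normalization.
V.~Marchenko \cite{marchenko} parametrized $\Xi$ by measures $\sigma$ on
$[-1,1]$. N.~Ikeda and S.~Taniguchi \cite{it,taniguchi} expressed its
elements through Gaussian processes whose covariance is given by $\sigma$.

Put $h_b(k)=k^{2b-1}$, and let $\cH$ be the Banach space of real series
$h=\sum_{b\ge1}t_bh_b$ with $\sum4^b|t_b|<\infty$.
The substitution $\beta_j\mapsto\beta_je^{-2h(\eta_j)}$ extends to a
homeomorphism $K(h)$ of $\Xi$, as was shown by S.~Kotani \cite{kotani}.
The commuting flows $K(th)$ form the KdV hierarchy: $K(xh_1)$ is the
shift, and $K(th_2)$ solves $\partial_tu=\frac14u'''-\frac32uu'$.
We call a probability measure on $\Xi$ \emph{invariant} if every
$K(th_b)$ preserves it, and \emph{ergodic} if it is an extreme point of
the set of invariant measures.

Invariant measures are the equilibrium states of this system.
The classical examples are the uniform measures on finite-gap tori
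(\cite{ffm}) and on certain infinite-gap tori (\cite{evy}).
The theory of soliton gases and of integrable turbulence
(\cite{zakharov,el,bde}) rests on two postulates about general ones.
The first is that an equilibrium state is specified by its density of
states alone; it is then called a generalized Gibbs ensemble.
The second is that a homogeneous initial state relaxes to the equilibrium
with the same density.
A classification of invariant states is known for the ideal gas
(\cite{es}).
For the KdV equation and the Toda lattice, the recent rigorous work
concerns particular states, such as the white noise (\cite{kmv,mixing})
and the thermal equilibrium (\cite{an}), or the structure of large
multi-solitons (\cite{doyon}).
We know of no earlier classification of the invariant measures of the
KdV hierarchy on a space which contains soliton gases.

Our first purpose is to prove the first postulate on $\Xi$.
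For a measure $\nu$ on $(0,1]$, set
$$
 G\nu(k)=\int G(k,\eta)\,\nu(d\eta),\quad
 G(k,\eta)=\log\Bigl|\frac{k+\eta}{k-\eta}\Bigr|,\quad
 \gamma_\nu(k)=\Re k-G\nu(k),
$$
and let
$$
 \cD=\{\nu\ge0\mid \gamma_\nu\ge0\text{ on }(0,1]\}.
$$
If $\nu$ is the density of states of a potential, written in the variable
$\eta$ for the energy $-\eta^2$, then $\gamma_\nu$ is its Lyapunov
exponent.
We show that the ergodic measures form a family $\{P_\nu\}_{\nu\in\cD}$
homeomorphic to $\cD$, and that $P_\nu$ is the only invariant measure
whose samples have the density $\nu$.
It is determined by
\begin{equation}\label{eq.main}
 \int_\Xi\prod_{a=1}^r\biggl(1-\int\frac{\sigma(dp)}{k_a^2-p^2}\biggr)dP_\nu
 =\frac{\det\bigl(w_{h_b}(k_a)/k_a\bigr)_{1\le a,b\le r}}
       {\prod_{a<a'}(k_{a'}^2-k_a^2)},\qquad r=1,2,\dots,
\end{equation}
where $w_h$ is obtained from $\nu$ by solving one linear integral
equation, (\ref{eq.state}) below.
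See Theorem~\ref{thm.main}\,(i) and (ii).

Our second purpose is to prove the second postulate for typical flows of
the hierarchy.
Starting from \emph{any} potential with the density $\nu$, the time
averages along a random flow converge in probability to $P_\nu$.
The random flow may be arbitrarily close to the KdV flow.
For the KdV flow itself we obtain less, namely the convergence of the
space-time averages of $u$, $u^2$, $u^3$ and $u^4$ to their equilibrium
values.
See Theorem~\ref{thm.main}\,(iii) and Corollary~\ref{cor.kdv}.

The proof turns on the fact that the integrand in (\ref{eq.main}) is a
Jacobian with respect to the times $t_1,\dots,t_r$.
Its average therefore depends only on the large scale behaviour of an
orbit, and we show that this behaviour is dictated by $\nu$.
Determinants of periods as averages over finite-gap tori are familiar
from the Whitham theory (\cite{ffm}).
The equation (\ref{eq.state}) was derived formally by G.~El \cite{el},
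and was studied by potential theory in \cite{kt}.
The realization of a prescribed density by stationary potentials goes back
to Kotani \cite{kotani85}.

The paper is arranged as follows.
In Sect.~\ref{sec:2} we recall the hierarchy, and show that the moments
in (\ref{eq.main}) determine an invariant measure.
In Sect.~\ref{sec:3} we derive (\ref{eq.state}) for an arbitrary density
of states.
The main theorem is stated and proved in Sect.~\ref{sec:4}.

\section{Reflectionless potentials and the KdV hierarchy}
\label{sec:2}

We first collect known facts; see \cite{lundina,marchenko,kotani}.
A function of $u\in\Xi$ is also regarded as a function of $x$, by
evaluating it at $u(\cdot+x)$, and a prime denotes the derivative in $x$.
Weak convergence of measures on $(0,1]$ refers to test functions
continuous on $[0,1]$.

The space $\Xi$ is compact and metrizable.
Its elements are real analytic and satisfy $-2\le u\le0$, and all the
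derivatives $u^{(j)}(0)$ are continuous on $\Xi$.
It contains every finite-gap potential for which the spectrum of
$H_u=-(d/dx)^2+u$ consists of $[0,\infty)$ and finitely many intervals in
$[-1,0)$.
The measure $\sigma$ depends continuously and injectively on $u$, and has
mass at most $1$.
For $k\notin[-1,1]$ put
$$
 m(k)=k-\int\frac{\sigma(dp)}{k+p},\qquad
 \rho(k)=m(k)-m(-k)=2k\biggl(1-\int\frac{\sigma(dp)}{k^2-p^2}\biggr).
$$
If $\pm\Re k>0$, then $m(k)$ is the logarithmic derivative of the
solution of $y''=(u+k^2)y$ which is square integrable at $\mp\infty$.
Thus $m'+m^2=u+k^2$, and $g=1/\rho$ is, for $\Re k>0$, the diagonal of
the kernel of $(H_u+k^2)^{-1}$.
The Riccati equation shows that the moments $s_j=\int p^j\sigma(dp)$ obey
\begin{equation}\label{eq.rec}
 s_0=-\frac u2,\qquad
 s_{j+1}=\frac12\Bigl(s_j'+\sum_{i=0}^{j-1}s_is_{j-1-i}\Bigr).
\end{equation}

For $u\in\Xi_0$, the Jost solution is $e^{kx}\chi(k)$, where
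$$
 \chi(k)=\prod_{j=1}^n\frac{k+p_j}{k+\eta_j},\qquad
 p_j=p_j(x)\in[-1,1],\qquad \lim_{x\to-\infty}\chi(k)=1 .
$$
Moreover $2kg(k)=\chi(k)\chi(-k)$.
Let $\varphi_j$ be the real normalized eigenfunction with the eigenvalue
$-\eta_j^2$, and put $\mu_u=\sum_j\varphi_j(0)^2\delta_{\eta_j}$.
Expanding in partial fractions, and then setting $k=0$, we have
\begin{equation}\label{eq.mu}
 2kg(k)=1+\int\frac{2\eta\,\mu_u(d\eta)}{k^2-\eta^2},\qquad
 \int\frac{\mu_u(d\eta)}{\eta}\le\frac12 .
\end{equation}
By continuity, (\ref{eq.mu}) holds for all $u\in\Xi$, with $\mu_u$ weakly
continuous in $u$.
It is the spectral measure of $H_u$ at the origin, restricted to the
negative energies $-\eta^2$.
We say that $u$ has the \emph{density of states} $\nu$, and write
$u\in\Xi_\nu$, if
$$
 \frac1x\int_0^x\mu_{u(\cdot+y)}\,dy\to\nu\quad\text{weakly as }x\to\pm\infty .
$$

Write $2kg=\sum_{j\ge0}g_jk^{-2j}$, and put
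$A_b(\lambda)=\sum_{j<b}g_j\lambda^{b-1-j}$.
This is a monic polynomial of degree $b-1$.
For $f=\sum t_bh_b\in\cH$, set $A_f=\sum t_bA_b$.
The functions $m$, $g$, $g'$ and $g''$ are bounded on compact subsets of
$\C\setminus[-1,1]$, uniformly on $\Xi$.
By Cauchy's estimate, $A_f$, $A_f'$ and $A_f''$ are therefore holomorphic
in $|\lambda|<4$, and locally bounded there, uniformly on $\Xi$.

Denote by $\partial_f$ the derivative along $K(tf)$, and abbreviate
$\partial_{h_b}$ to $\partial_b$.
For $u\in\Xi_0$, let $\psi(k)$ be $e^{h(k)}$ times the value of $\chi(k)$
at $K(h)u$.
As a function of $h$, it satisfies the Lax equations
\begin{equation}\label{eq.lax}
 \psi''=(u+k^2)\psi,\qquad
 \partial_f\psi=A_f(k^2)\psi'-\tfrac12A_f'(k^2)\psi ,
\end{equation}
the coefficients being evaluated at $K(h)u$.
We also have $\partial_bu=-2g_b'$.
The action $(h,u)\mapsto K(h)u$ is jointly continuous on $\cH\times\Xi$.
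This can be read off from the equation
$\partial_fm=(A_fm-\frac12A_f')'$.
Once the $x$-derivatives are eliminated by the Riccati equation, its right
hand side is a Lipschitz function of $m$ in the uniform norm on $|k|=3/2$,
with a constant $O(\|f\|_{\cH})$, so Gronwall's inequality applies.
In particular, an invariant measure is preserved by all $K(h)$, $h\in\cH$.

For $k\in U=\{|k|<2\}\setminus[-1,1]$ and $u\in\Xi$, define
$$
 \Lambda(u,h;k)=\int_0^1\bigl(A_h(k^2)\rho(k)\bigr)(K(sh)u)\,ds .
$$
If $u\in\Xi_0$, then by (\ref{eq.lax}) this is the increment of
$\log(\psi(k)/\psi(-k))$ from $0$ to $h$.
Hence, first on $\Xi_0$ and then by continuity on $\Xi$,
\begin{equation}\label{eq.dLambda}
 \partial_f\Lambda(u,h;k)=\bigl(A_f(k^2)\rho(k)\bigr)(K(h)u).
\end{equation}
So $\Lambda$ is Lipschitz in $h$, uniformly in $u$.
Since the $A_b$ are monic, Vandermonde's formula gives
\begin{equation}\label{eq.jac}
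 \det\bigl(\partial_b\Lambda(u,h;k_a)\bigr)_{1\le a,b\le r}
 =\prod_{a<a'}(k_{a'}^2-k_a^2)\prod_{a=1}^r\rho(k_a)(K(h)u).
\end{equation}

We shall use the \emph{weak continuity of Jacobians} (see \cite{ball}).
If equi-Lipschitz maps $F_n:\R^r\to\C^r$ converge pointwise to $F$, then
$\det\nabla F_n\to\det\nabla F$ weakly$^*$ in $L^\infty(\R^r)$.

The function $\rho$ sees only the even part of $\sigma$, but this is
enough for our purpose.

\begin{prop}\label{prop.det}
An invariant measure $P$ is determined by the integrals
$\int\rho(k_1)\cdots\rho(k_r)\,dP$, $r\ge1$, $k_a\in U$.
\end{prop}

The proof uses an algebraic fact, (\ref{eq.span}) below.
A description of the KdV fields of this form was proposed by Babelon,
Bernard and Smirnov \cite{bbs}.

\begin{proof}
Let $\cR=\R[u,u',u'',\dots]$. We claim that
\begin{equation}\label{eq.span}
 \cR=\R[s_0,s_2,s_4,\dots]+\sum_{b\ge1}\partial_b\cR .
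\end{equation}
Give $u^{(j)}$ the weight $j+2$.
By (\ref{eq.rec}), $s_j$ is homogeneous of weight $j+2$, and its linear
part is $-2^{-j-1}u^{(j)}$.
Hence $\partial_bu=-2g_b'$ is homogeneous of weight $2b+1$, and its linear
part is $4^{1-b}u^{(2b-1)}$.

Identify the elements of $\cR$ of degree $n$ with the symmetric polynomials
in $z_1,\dots,z_n$, by sending $u^{(j_1)}\cdots u^{(j_n)}$ to the
symmetrization of $z_1^{j_1}\cdots z_n^{j_n}$.
Up to terms of higher degree, $\partial_b$ acts as multiplication by
$4^{1-b}\sum_iz_i^{2b-1}$.
Up to such terms, the products of $n$ factors $s_{2j}$ span the symmetric
polynomials in $z_1^2,\dots,z_n^2$.
Now the power sums generate all symmetric polynomials.
So every symmetric polynomial is the sum of one in the $z_i^2$ and an
element of the ideal generated by the odd power sums.
Thus an element of $\cR$ of degree $n$ and of given weight belongs to the
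right hand side of (\ref{eq.span}), up to terms of the same weight and of
higher degree.
The degree is at most half the weight, and (\ref{eq.span}) follows by
downward induction.

The given integrals determine those of the elements of
$\R[s_0,s_2,\dots]$, by Laurent expansion.
The integral of an element of $\partial_b\cR$ vanishes by invariance.
Finally $\cR$, evaluated at $x=0$, is an algebra of continuous functions
which separates the points of $\Xi$, because potentials are analytic.
It is therefore dense in $C(\Xi)$.
\end{proof}

\section{The equation of state}
\label{sec:3}

\subsection{Counting solitons}

In this subsection $u\in\Xi_0$.
Put $I_j=\int_{-\infty}^x\varphi_j^2$, which is the part of the $j$th
soliton lying to the left of $x$.
Let $L(k,\eta)=\log\frac{k+\eta}{k-\eta}$, with the branch vanishing at
$k=\infty$.
The first lemma is a version of the Thouless formula (cf.\ \cite{jm}).

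\begin{lem}\label{lem.thouless}
For $k\in U$ and $h\in\cH$,
$$
 \Lambda(u,h;k)=2h(k)-2\sum_j\{I_j(K(h)u)-I_j(u)\}L(k,\eta_j)+O(1),
$$
where the last term is bounded by a constant depending only on $k$.
\end{lem}

\begin{proof}
Let $\Re k>0$, $k\notin(0,1]$, $\lambda=k^2$, and $q=\partial_\lambda m$.
Then $q'=1-2mq$.
Since $g'=\{m(k)+m(-k)\}g$, we have $(gq)'=g-q$.
Hence
$$
 (\partial_\lambda\log\chi)'=q-\frac1{2k}=\Bigl(g-\frac1{2k}\Bigr)-(gq)' .
$$
Integrate this from $x=-\infty$, where $gq\to1/4k^2$, and use
(\ref{eq.mu}). We obtain
$$
 \partial_k\log\chi=-\sum_jI_j\,\partial_kL(k,\eta_j)
 +\Bigl(\frac1{2k}-g\,\partial_km\Bigr).
$$
Both sides are rational in $k$, so this holds for all $k\notin[-1,1]$.
The last bracket is locally bounded, and is $O(|k|^{-3})$ at infinity,
uniformly in $u$.
Integration from $k=\infty$ along a ray gives
$\log\chi(k)=-\sum_jI_jL(k,\eta_j)+O(1)$.
Apply this at $\pm k$, to $u$ and to $K(h)u$.
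\end{proof}

Fix $h\in\cH$ and $0<\delta<1$.
Let
$$
 \lambda=k^2=a+i\eps,\qquad \delta\le a\le2,\quad 0<\eps<1,\quad \Re k>0 .
$$
Set $\psi_\mp=\psi(\pm k)$, and
$$
 J_-=\int_{-\infty}^x|\psi_-|^2,\quad J_+=\int_x^\infty|\psi_+|^2,\quad
 \phi=\frac14\log\frac{J_-}{J_+},\quad
 M=\sum_j\mathsf p_\eps(a-\eta_j^2)I_j ,
$$
where $\mathsf p_\eps(s)=\eps/\pi(s^2+\eps^2)$.
We consider these quantities on the plane
$\{th+xh_1\mid(t,x)\in\R^2\}\subset\cH$.
The next lemma says that the gradients of $\phi$ and $M$ are almost
parallel.

\begin{lem}\label{lem.parallel}
There is a constant $C$, depending only on $h$ and $\delta$, such that the
following hold at every $(t,x)$.\\
(i) $|\nabla\phi|\le C$ and $\sum_j|\nabla I_j|/\eta_j\le C$.\\
(ii) Each of the functions $F=\phi$ and $F=I_j$ satisfies $F_x\ge0$ and
$$
 |F_t(t,x)|\le C\int_{-1}^1F_x(t,x+y)\,dy .
$$
(iii) $\displaystyle\int_\delta^2|\phi_xM_t-\phi_tM_x|\,da\le C\eps\log(2/\eps)$.\\
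Moreover, $\phi-\frac12\log|\psi_-/\psi_+|$ is bounded by a constant
depending only on $\lambda$.
\end{lem}

\begin{proof}
For a solution $y$, write $\mathbf y$ for the column vector $(y,y')$.
For $f\in\{h,h_1\}$ put
$$
 S_f(\lambda)=\begin{pmatrix}(u+\lambda)A_f-\frac12A_f''&\frac12A_f'\\[2pt]
 \frac12A_f'&-A_f\end{pmatrix},\qquad
 D_f=\frac{S_f(\lambda)-S_f(\bar\lambda)}{\lambda-\bar\lambda}.
$$
If $y$ and $\tilde y$ solve (\ref{eq.lax}) with the parameters $\lambda$
and $\tilde\lambda$, then $W=y'\tilde y-y\tilde y'$ satisfies
$$
 W'=(\lambda-\tilde\lambda)y\tilde y,\qquad
 \partial_fW={}^t\mathbf y\{S_f(\lambda)-S_f(\tilde\lambda)\}\tilde{\mathbf y}.
$$
Taking $\tilde y=\bar y$, we get
$J_\mp=|\psi_\mp|^2|\Im m(\pm k)|/\eps$.
Since $|\Im m(\pm k)|\ge\Im k$ and $m$ is bounded, the last assertion
follows. We also get $\partial_fJ_\mp=\pm\bpsi_\mp^*D_f\bpsi_\mp$, so that
\begin{equation}\label{eq.dphi}
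 4\,\partial_f\phi=\operatorname{tr}(D_fR),\qquad
 R=\Re\biggl(\frac{\bpsi_-\bpsi_-^*}{J_-}+\frac{\bpsi_+\bpsi_+^*}{J_+}\biggr).
\end{equation}
Let $k\to\eta_j$ in the formula for $\partial_fJ_-$.
The limit $\psi(\eta_j)$ is an eigenfunction, and letting $x\to\infty$
shows that its norm is conserved.
Hence, with a dot for the derivative in $\lambda$,
\begin{equation}\label{eq.dI}
 \partial_fI_j={}^t\bphi_j\,\dot S_f(\eta_j^2)\,\bphi_j .
\end{equation}

Since $u$ and $\lambda$ are bounded, $|\mathbf y(x)|^2$ is at most a
constant times the integral of $|y|^2$ over $[x-1,x]$, and likewise over
$[x,x+1]$.
Combine this with (\ref{eq.dphi}), (\ref{eq.dI}), (\ref{eq.mu}), the
monotonicity of $J_\pm$ in $x$, and
$4\phi_x=|\psi_-|^2/J_-+|\psi_+|^2/J_+$.
This gives (i) and (ii), and also $\sum_j|\bphi_j|^2\le C$.

To prove (iii), let $\Gamma(x,y)$ be the kernel of $(H_u+\lambda)^{-1}$.
For a real unit vector $\mathbf c=(c_0,c_1)$, consider the function
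$y\mapsto c_0\Gamma(x,y)+c_1\partial_x\Gamma(x,y)$.
It equals $(\mathbf c\cdot\bpsi_+(x))\psi_-(y)/2k$ for $y<x$, and
$(\mathbf c\cdot\bpsi_-(x))\psi_+(y)/2k$ for $y>x$.
So the square of its $L^2$-norm is
$J_-J_+\,{}^t\mathbf cR\mathbf c/4|k|^2$.
Its component along $\varphi_j$ is
$\mathbf c\cdot\bphi_j(x)/(\lambda-\eta_j^2)$.
Its projection to the spectral subspace of $[0,\infty)$ has norm at most
$C$ times the norm of the same function for $\lambda=2$, because
$|(E+2)/(E+\lambda)|\le C$ for $E\ge0$.
The latter norm is bounded uniformly in $u$, as it is expressed by $g$, $m$
and $\partial_km$ at $k=\pm\sqrt2$.
Therefore
$$
 \sum_j\frac{\bphi_j\,{}^t\bphi_j}{|\lambda-\eta_j^2|^2}
 =\frac{J_-J_+}{4|k|^2}R+O(1).
$$
We also have $\dot S_f(\eta_j^2)=D_f+O(|\lambda-\eta_j^2|)$.
Hence (\ref{eq.dphi}) and (\ref{eq.dI}) yield
$$
 \partial_fM=\frac{\eps J_-J_+}{\pi|k|^2}\,\partial_f\phi+O(\theta),\qquad
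 \theta=\eps+\eps\sum_j\frac{|\bphi_j|^2}{|\lambda-\eta_j^2|}.
$$
The factor in front of $\partial_f\phi$ is the same for $f=h$ and $f=h_1$.
By (i), $|\phi_xM_t-\phi_tM_x|\le C\theta$.
Finally, $\int_\delta^2\theta\,da\le C\eps\log(2/\eps)$.
\end{proof}

\subsection{Orbits on a large scale}

For $\nu\in\cD$ and $\Re k\ge0$, we have $0\le G\nu(k)\le G\nu(|k|)\le1$.
In particular $\nu$ has no atoms.
Letting $k\to0$ in $G\nu(k)/k\le1$ gives $\int\nu(d\eta)/\eta\le1/2$.
With the lower semicontinuity of $G$, this shows that $\cD$ is weakly
compact.
If $|\mu|$ is dominated by a finite sum of elements of $\cD$, we write
\begin{equation}\label{eq.energy}
 \|\mu\|^2=\int G\mu\,d\mu
 =2\int_0^\infty\Bigl(\int\sin(\xi\eta)\,\mu(d\eta)\Bigr)^2\frac{d\xi}{\xi}.
\end{equation}
This vanishes only for $\mu=0$.
Cutting off an odd function $f$ and taking its sine transform, we also see
that
\begin{equation}\label{eq.dual}
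 \Bigl|\int f\,d\mu\Bigr|\le C\|f\|_{H^1(-2,2)}\|\mu\| .
\end{equation}

We say that a sequence $(u_n,T_n)\in\Xi\times(0,\infty)$ \emph{has the
density} $\nu$ if $T_n\to\infty$ and
$$
 \frac1{T_n}\int_0^{T_nx}\mu_{u_n(\cdot+y)}\,dy\to x\nu
 \quad\text{weakly, for every }x\in\R .
$$
If $u\in\Xi_\nu$, then $(u,T_n)$ has the density $\nu$ whenever
$T_n\to\infty$.

\begin{thm}\label{thm.state}
Suppose that $(u_n,T_n)$ has the density $\nu$. Then $\nu\in\cD$.
For every $h\in\cH$, the equation
\begin{equation}\label{eq.state}
 \gamma_\nu v+G(v\nu)=h\qquad\nu\text{-a.e.}
\end{equation}
has a unique solution $v=v_h\in L^\infty(\nu)$, and for $k\in U$
\begin{equation}\label{eq.w}
 \lim_{n\to\infty}\frac{\Lambda(u_n,T_nh;k)}{2T_n}
 =w_h(k):=h(k)-\int L(k,\eta)v_h(\eta)\,\nu(d\eta).
\end{equation}
\end{thm}

Note that $v_{h_1}=1$.
For $h=h_2$, (\ref{eq.state}) is El's equation of state for the effective
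velocities of solitons.

\begin{proof}
Since $\mu_u$ and $\Lambda$ are continuous in $u$, we may assume that
$u_n\in\Xi_0$, the function $h$ and the point $k$ in (\ref{eq.w}) being
fixed.

\emph{Step 1.}
Using the quantities of the previous subsection for $u_n$, put
$$
 N_n(t,x)=\frac1{T_n}\sum_j\{I_j(T_nt,T_nx)-I_j(0,0)\}\delta_{\eta_j}.
$$
By Lemma~\ref{lem.parallel}\,(i), these signed measures are equi-Lipschitz
in $(t,x)$ for the total variation, and put uniformly small mass near
$\eta=0$.
Along a subsequence they converge weakly, for all $(t,x)$, to a limit
$N(t,x)$. By assumption $N(0,x)=x\nu$.

Rescale $\phi$ and $M$ in the same way.
By Lemma~\ref{lem.thouless} and the last assertion of
Lemma~\ref{lem.parallel}, for each $\lambda=k^2=a+i\eps$ they converge to
the Lipschitz functions
$$
 \bar\phi=\Re\{xk+th(k)\}-G\bigl(N(t,x)\bigr)(k),\qquad
 \bar M=\int\mathsf p_\eps(a-\eta^2)\,N(t,x;d\eta).
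$$
At $t=0$ we have $\bar\phi=\gamma x$ and $\bar M=\alpha x$, where
$\gamma=\gamma_\nu(k)$ and $\alpha=\int\mathsf p_\eps(a-\eta^2)\nu(d\eta)$.
Since $\phi_x\ge0$, we have $\gamma\ge0$.
Letting $\eps\to0$ and using Fatou's lemma, we see that $\nu\in\cD$.

By Lemma~\ref{lem.parallel}\,(ii), there is a constant $c$, independent of
$a$ and $\eps$, such that $\bar\phi$, $\bar M$ and $N$ are nondecreasing in
the directions $(t,x)=(\pm1,c)$.
In particular
\begin{equation}\label{eq.speed}
 |\bar\phi(1,0)|\le c\gamma,\qquad|\bar M(1,0)|\le c\alpha,\qquad
 N(1,0)=v\nu\ \text{ with }|v|\le c .
\end{equation}
Put
$$
 \mathcal E(a)=\int_0^1\!\int_{-4c}^{4c}
 |\bar\phi_x\bar M_t-\bar\phi_t\bar M_x|\,dx\,dt .
$$
The weak continuity of Jacobians, Fatou's lemma and
Lemma~\ref{lem.parallel}\,(iii) give
\begin{equation}\label{eq.E}
 \int_\delta^2\mathcal E(a)\,da\le C\eps\log(2/\eps).
\end{equation}

\emph{Step 2.}
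Set $X=\gamma\bar M-\alpha\bar\phi$ and $Y=\gamma\bar M+\alpha\bar\phi$.
Then $X(0,\cdot)=0$, $|X_x|\le Y_x$, $|Y_t|\le cY_x$, and
$|dX\wedge dY|=2\alpha\gamma\,|d\bar\phi\wedge d\bar M|$.
Apply Stokes' formula to the form $|X|\,dY$ on the trapezoid
$\{0\le t\le1,\ |x|\le4c-ct\}$.
The bottom contributes nothing.
As $t$ increases, $Y$ does not increase on the right side and does not
decrease on the left side, so these sides may be dropped. Thus
$$
 \int_{-3c}^{3c}|X(1,x)|\,Y_x(1,x)\,dx\le2\alpha\gamma\,\mathcal E(a).
$$
Let $X_0=|X(1,0)|$. By (\ref{eq.speed}),
$$
 Y(1,3c)-Y(1,0)\ge Y(0,2c)-Y(0,c)=2c\alpha\gamma\ge X_0 .
$$
Moreover $|X(1,x)|\ge X_0-\{Y(1,x)-Y(1,0)\}$ for $x\ge0$.
Hence the last integral is at least $X_0^2/2$, and
$X_0^2\le4\alpha\gamma\,\mathcal E(a)$.
Since $\gamma\le2$ and $\int\alpha\,da\le\nu((0,1])$, the Schwarz
inequality and (\ref{eq.E}) imply
\begin{equation}\label{eq.X}
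 \lim_{\eps\to0}\int_\delta^2
 |\gamma\bar M(1,0)-\alpha\bar\phi(1,0)|\,da=0 .
\end{equation}

\emph{Step 3.}
Let $|\mu|\le C\nu$ and $f\in C_c((\delta,2))$.
The function $G\mu(\sqrt\lambda)$ is bounded and harmonic in the upper half
plane. By Poisson's formula, for each $\eta\in(0,1]$,
$$
 \int f(a)\,G\mu(\sqrt{a+i\eps})\,\mathsf p_\eps(a-\eta^2)\,da
 =f(\eta^2)\,G\mu\bigl(\sqrt{\eta^2+2i\eps}\,\bigr)+o(1).
$$
This converges boundedly to $f(\eta^2)G\mu(\eta)$ as $\eps\to0$.
Indeed $G(k,\eta')=2\log|k+\eta'|-\log|k^2-\eta'^2|$, and the second term is
monotone in $\eps$.
Use this with $\mu=\nu$ and $\mu=v\nu$ in (\ref{eq.X}). We obtain
$$
 \int f(\eta^2)\bigl\{\gamma_\nu v-h+G(v\nu)\bigr\}(\eta)\,\nu(d\eta)=0 .
$$
Since $f$ and $\delta$ are arbitrary, $v$ solves (\ref{eq.state}).

The difference $\tilde v$ of two solutions satisfies
$\int\gamma_\nu\tilde v^2d\nu+\|\tilde v\nu\|^2=0$, and so vanishes.
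Hence $N(1,0)$ does not depend on the subsequence, and (\ref{eq.w}) follows
from Lemma~\ref{lem.thouless}.
\end{proof}

\section{Invariant measures}
\label{sec:4}

By a \emph{random flow} we mean a series $h=\sum_b\xi_bh_b$ which belongs to
$\cH$ almost surely, where the $\xi_b$ are independent real random
variables, each having a probability density.
The expectation over $h$ is denoted by $\E$.
The following is our main result.

\begin{thm}\label{thm.main}
(i) For every $\nu\in\cD$, there is exactly one invariant measure $P_\nu$
such that $P_\nu(\Xi_\nu)=1$.
The mapping $\nu\mapsto P_\nu$ is a homeomorphism of $\cD$ onto the set of
ergodic measures.
Every invariant measure is $\int P_\nu\,\pi(d\nu)$ for a unique probability
measure $\pi$ on $\cD$.\\
(ii) For every $\nu\in\cD$ and $h\in\cH$, the equation (\ref{eq.state}) has
a unique bounded solution.
With $w_h$ defined by (\ref{eq.w}), $P_\nu$ is the only invariant measure
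which satisfies (\ref{eq.main}) for all $r$ and all $k_a\in U$ with distinct
squares.\\
(iii) Let $u\in\Xi_\nu$, $F\in C(\Xi)$, and let $h$ be a random flow. Then
$$
 \lim_{|t|\to\infty}\E\,F(K(th)u)=\int F\,dP_\nu ,
$$
and
$$
 \lim_{T\to\infty}\E\,\biggl|\frac1T\int_0^TF(K(th)u)\,dt
 -\int F\,dP_\nu\biggr|^2=0 .
$$
\end{thm}

\begin{cor}\label{cor.kdv}
Let $u\in\Xi_\nu$, and let $u(t,x)=(K(th_2)u)(x)$ be the solution of the KdV
equation. For every bounded open set $B\ne\emptyset$ in $\R^2$ and
$j=1,2,3,4$,
$$
 \lim_{T\to\infty}\frac1{|TB|}\iint_{TB}u(t,x)^j\,dt\,dx
 =\int u(0)^j\,P_\nu(du).
$$
\end{cor}

Some comments precede the proof.

\begin{rem}
(a) If a random potential in $\Xi$ is stationary and ergodic in $x$, then
almost every sample lies in $\Xi_\nu$, where $\nu$ is the mean of $\mu_u$.
So (iii) applies to it.
Two such random potentials with the same density of states relax to the same
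state, whatever their spectral types or correlations are.

\noindent
(b) The uniform measure on a finite-gap torus is invariant, and is carried
by a single $\Xi_\nu$. It is therefore $P_\nu$.
By the continuity in (i), finite-gap potentials with uniformly distributed
phases converge in law whenever their densities of states converge.
The limit depends only on the limiting density.

\noindent
(c) In (iii), $h$ may be confined to an arbitrarily small neighbourhood of
$h_2$. Exceptional flows cannot be avoided in general, since a finite-gap
torus carries resonant flows.
We do not decide for which $u$ the KdV flow alone has the property (iii).
Corollary~\ref{cor.kdv} shows that the mean, the variance, the skewness and
the kurtosis reach their equilibrium values in any case.
\end{rem}

The proof of Theorem~\ref{thm.main} occupies the next five lemmas.
We call $\nu$ \emph{attainable} if some sequence $(u_n,T_n)$ has the density
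$\nu$.

\begin{lem}\label{lem.limit}
Suppose that $(u_n,T_n)$ has the density $\nu$, and let $h$ be a random
flow. Then the law of $K(T_nh)u_n$ converges to an invariant measure $P_\nu$
which depends only on $\nu$.
It is the only invariant measure satisfying (\ref{eq.main}), and
\begin{equation}\label{eq.current}
 \int A_b(k^2)\rho(k)\,dP_\nu=2w_{h_b}(k),\qquad b\ge1,\ k\in U .
\end{equation}
\end{lem}

\begin{proof}
Let $P$ be a limit point of these laws.
Applying $K(sh_b)$ to $K(T_nh)u_n$ amounts to replacing $\xi_b$ by
$\xi_b+s/T_n$. This changes the law of $h$ by $o(1)$ in total variation.
Hence $P$ is invariant.

Fix $k_1,\dots,k_r\in U$, and freeze the $\xi_b$ with $b>r$.
The maps
$$
 (\xi_1,\dots,\xi_r)\mapsto
 \bigl(\Lambda(u_n,T_nh;k_a)/2T_n\bigr)_{1\le a\le r}
$$
are equi-Lipschitz.
By Theorem~\ref{thm.state}, they converge pointwise to $(w_h(k_a))_a$, which
is affine because $v_h$ is linear in $h$.
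So their Jacobians converge weakly$^*$ to the constant
$\det(w_{h_b}(k_a))$.
Integrate against the density of $(\xi_1,\dots,\xi_r)$, and then over the
remaining variables.
By (\ref{eq.jac}), we obtain (\ref{eq.main}) for $P$.
The same argument for a single partial derivative gives (\ref{eq.current}),
by (\ref{eq.dLambda}).
By Proposition~\ref{prop.det}, $P$ is determined by $\nu$.
\end{proof}

\begin{lem}\label{lem.attain}
Every $\nu\in\cD$ is attainable, and $\nu\mapsto P_\nu$ is continuous.
\end{lem}

\begin{proof}
Let $\nu_j$ be attainable and converge to $\nu$. Fix $h$ and $k$.
From a sequence with the density $\nu_j$, choose one term $(u_j,T_j)$ with
$T_j\ge j$.
Choose it so late that the limit defining the density is reached within
$1/j$ for $|x|\le j$, in a metric for the weak topology, and that the limit
(\ref{eq.w}) is reached within $1/j$.
Then $(u_j,T_j)$ has the density $\nu$, so $\nu$ is attainable.
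By Theorem~\ref{thm.state}, the value $w_h(k)$ for $\nu_j$ converges to that
for $\nu$.
Hence every limit point of $P_{\nu_j}$ is invariant and satisfies
(\ref{eq.main}) for $\nu$. Thus $P_{\nu_j}\to P_\nu$.

It remains to show that the attainable measures are dense in $\cD$.
Let $\nu\in\cD$ and let $\tau>0$ be small.
Restrict $\nu$ to $[\tau,1]$, average its images under the dilations with
factors in $(1-\tau,1)$ against a smooth density, and multiply the result by
$(1-\tau)^2$.
Since $G(k,\eta)$ is invariant under dilations, the new measure satisfies
$\gamma_\nu(k)\ge\tau k$.
It has a bounded density with compact support in $(0,1)$, and it converges to
the original one as $\tau\to0$.
So we may assume that $\nu$ has these properties.

We use the exponentially narrow bands of \cite{el}.
Divide $(0,1]$ into intervals $\Delta_i$ of length $1/n$ with midpoints
$c_i$, and discard those with $\nu(\Delta_i)=0$.
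Let $E_i$ be the closed interval with the midpoint $c_i$ and the length
$\exp\{-\gamma_\nu(c_i)/\nu(\Delta_i)\}$.
This length is exponentially small in $n$, uniformly in $i$.
Put $E=\bigcup E_i$ and $\tilde\nu=\sum_i\nu(\Delta_i)\omega_i$, where
$\omega_i$ is the arcsine law on $E_i$.
For $k\in E_i$ we have $\int\log|k-\eta|\,\omega_i(d\eta)=\log(|E_i|/4)$.
So the $i$th term contributes $\gamma_\nu(c_i)+O(1/n)$ to $G\tilde\nu(k)$.
The other terms contribute $G\nu(c_i)+O(n^{-1}\log n)$.
Hence $G\tilde\nu(k)=k+o(1)$, uniformly on $E$.

Take a finite-gap potential with the spectrum
$\{-\eta^2\mid\eta\in E\}\cup[0,\infty)$.
It is quasi-periodic, and has a density of states $\nu_E$ carried by $E$.
Its Lyapunov exponent vanishes on the spectrum, that is, $G\nu_E(k)=k$ on
$E$. Therefore
$$
 \|\nu_E-\tilde\nu\|^2=\int\{\eta-G\tilde\nu(\eta)\}\,(\nu_E-\tilde\nu)(d\eta)\to0
 \qquad(n\to\infty).
$$
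Since $\tilde\nu\to\nu$ weakly, (\ref{eq.dual}) and the compactness of $\cD$
show that $\nu_E\to\nu$.
\end{proof}

We have not yet excluded that $P_\nu$ is a mixture of states with other
densities.
For $\nu\in\cD$, a bounded function $s$ and an odd polynomial $f$, put
$$
 Q_\nu(s)=\int\gamma_\nu s^2\,d\nu+\|s\nu\|^2,\qquad
 C_\nu(f)=\int fv_f\,d\nu .
$$
We write $Q_\nu(\cdot,\cdot)$ for the associated nonnegative bilinear form.
By (\ref{eq.state}),
\begin{equation}\label{eq.Q}
 Q_\nu(v_f,s)=\int fs\,d\nu,\qquad
 Q_\nu(s-v_f)=Q_\nu(s)-2\int fs\,d\nu+C_\nu(f).
\end{equation}

\begin{lem}\label{lem.extreme}
Let $\pi$ be a probability measure on $\cD$ with the mean $\bar\nu$.
If $\int C_\nu(f)\,\pi(d\nu)=C_{\bar\nu}(f)$ for all odd polynomials $f$,
then $\pi$ is the unit mass at $\bar\nu$.
\end{lem}

\begin{proof}
Let $s$ be a smooth function of $\eta^2$, and let $\bar v_f$ be the solution
of (\ref{eq.state}) for $\bar\nu$ and $f$.
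Integrating the inequality $Q_\nu(s-v_f)\ge0$ with respect to $\pi$, and
using (\ref{eq.Q}) twice, we have
\begin{equation}\label{eq.Qineq}
 \int Q_\nu(s)\,\pi(d\nu)\ge2\int fs\,d\bar\nu-C_{\bar\nu}(f)
 =Q_{\bar\nu}(s)-Q_{\bar\nu}(s-\bar v_f).
\end{equation}
We claim that the last term can be made arbitrarily small.
On $(0,1]$, the function $\gamma_{\bar\nu}s+G(s\bar\nu)$ coincides with
$$
 F(k)=ks(k)+\int G(k,\eta)\{s(\eta)-s(k)\}\,\bar\nu(d\eta).
$$
This is odd in $k$. It is Lipschitz on $[-2,2]$, because
$\partial_kG=2\eta/(\eta^2-k^2)$ and $G\bar\nu$ is bounded.
By (\ref{eq.Q}) and (\ref{eq.dual}),
$$
 Q_{\bar\nu}(s-\bar v_f)=\int(F-f)(s-\bar v_f)\,d\bar\nu
 \le C\|F-f\|_{H^1(-2,2)}\,Q_{\bar\nu}(s-\bar v_f)^{1/2}.
$$
Odd polynomials approximate $F$ in $H^1(-2,2)$, which proves the claim.
Thus (\ref{eq.Qineq}) gives $\int Q_\nu(s)\,\pi(d\nu)\ge Q_{\bar\nu}(s)$.

Apply this to $s=\cos(\xi\eta^2)$ and $s=\sin(\xi\eta^2)$, and add the two
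inequalities. The sum of the two values of $Q_\nu$ is
$$
 \int\gamma_\nu\,d\nu
 +\iint G(\eta,\eta')\cos\{\xi(\eta^2-\eta'^2)\}\,\nu(d\eta)\nu(d\eta').
$$
Average over $\xi\in[0,R]$ and let $R\to\infty$.
The double integral tends to $0$ boundedly, since $\nu$ has no atoms and
$G\nu\le1$.
We obtain
$\int(\int\gamma_\nu d\nu)\,\pi(d\nu)\ge\int\gamma_{\bar\nu}d\bar\nu$.
As $\int\gamma_\nu d\nu=\int\eta\,d\nu-\|\nu\|^2$, this means
$$
 \int\|\nu-\bar\nu\|^2\,\pi(d\nu)=\int\|\nu\|^2\,\pi(d\nu)-\|\bar\nu\|^2\le0 .
 \qedhere
$$
\end{proof}

\begin{lem}\label{lem.i}
The assertions (i) and (ii) of Theorem~\ref{thm.main} hold.
\end{lem}

\begin{proof}
Let $P$ be invariant.
By Birkhoff's theorem for the shift, $P$-almost every $u$ has a density of
states $\nu(u)$. It lies in $\cD$ by Theorem~\ref{thm.state}.
Let $\pi$ be its law.
For a random flow $h$ and $F\in C(\Xi)$, invariance and
Lemma~\ref{lem.limit} give
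$$
 \int F\,dP=\lim_{T\to\infty}\int\E\,F(K(Th)u)\,P(du)
 =\int\Bigl(\int F\,dP_\nu\Bigr)\pi(d\nu).
$$
Thus $P=\int P_\nu\,\pi(d\nu)$.
In particular, $P(\Xi_\nu)=1$ implies $P=P_\nu$.

Apply this to $P=P_{\bar\nu}$ with $\bar\nu\in\cD$, which is defined by
Lemmas~\ref{lem.limit} and \ref{lem.attain}.
By (\ref{eq.current}), the function $w_{h_b}$ for $\bar\nu$ is the
$\pi$-mean of the functions $w_{h_b}$ for $\nu$.
Comparing Laurent coefficients, we see that the same is true of
$\int fv_{h_b}d\nu$ for every odd polynomial $f$.
For $b=1$, this says that $\bar\nu$ is the mean of $\pi$.
By linearity, it also gives the other hypothesis of
Lemma~\ref{lem.extreme}.
Hence $\pi$ is the unit mass at $\bar\nu$, that is,
$P_{\bar\nu}(\Xi_{\bar\nu})=1$.

The sets $\Xi_\nu$ are disjoint.
So $\nu\mapsto P_\nu$ is injective, and in any representation
$P=\int P_\nu\,\pi(d\nu)$ the measure $\pi$ must be the law of $\nu(u)$.
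It follows that the extreme invariant measures are exactly the $P_\nu$.
Being a continuous injection of a compact space, $\nu\mapsto P_\nu$ is a
homeomorphism onto its image.
This proves (i).
The assertion (ii) follows from Theorem~\ref{thm.state} and
Lemmas~\ref{lem.limit} and \ref{lem.attain}.
\end{proof}

\begin{lem}\label{lem.iii}
The assertion (iii) of Theorem~\ref{thm.main} holds.
\end{lem}

\begin{proof}
The first limit is Lemma~\ref{lem.limit}, applied to $h$ and to $-h$.
Multiplying the densities of finitely many $\xi_b$ by bounded nonnegative
functions, and normalizing, produces another random flow.
Hence the law of the pair $(h,K(th)u)$ converges, as $t\to\infty$, to the
product of the law of $h$ and $P_\nu$.

We may assume that $\int F\,dP_\nu=0$.
Put $F_T(h,u)=T^{-1}\int_0^TF(K(th)u)\,dt$, which is bounded and continuous
on $\cH\times\Xi$.
For fixed $R$,
$$
 F_T(h,u)=\frac1T\int_0^TF_R(h,K(th)u)\,dt+O(R/T).
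$$
By the Schwarz inequality and the convergence of the pair,
$$
 \limsup_{T\to\infty}\E|F_T(h,u)|^2\le\E\int|F_R(h,\cdot)|^2dP_\nu
 =\frac1{R^2}\int_0^R\!\!\int_0^Rc(t-t')\,dt\,dt',
$$
where $c(t)=\int F(\tilde u)\,\E F(K(th)\tilde u)\,P_\nu(d\tilde u)$.
Since $P_\nu(\Xi_\nu)=1$, the first limit in (iii) shows that $c(t)\to0$ as
$|t|\to\infty$. It remains to let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.kdv}]
By Theorem~\ref{thm.state}, the function
$\Lambda(u,T(xh_1+th_2);k)/2T$ converges to $xw_{h_1}(k)+tw_{h_2}(k)$.
Use (\ref{eq.jac}) with $r=2$, the weak continuity of Jacobians, and
(\ref{eq.main}).
It follows that the averages of $\rho(k_1)\rho(k_2)$ over $TB$ converge to
$\int\rho(k_1)\rho(k_2)\,dP_\nu$.
Taking Laurent coefficients, we get the same for $s_{2i}$ and
$s_{2i}s_{2j}$.
It is also true for the $x$-derivative of an element of $\cR$, for which
both the limit and the integral vanish.

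Write $\equiv$ for equality modulo such derivatives, and put
$s=s_0=-u/2$. From (\ref{eq.rec}) we find
\begin{gather*}
 s_4\equiv\tfrac12s^3-\tfrac18s'^2,\qquad
 s_0s_2\equiv\tfrac12s^3-\tfrac14s'^2,\qquad
 s_2^2\equiv\tfrac14s^4-\tfrac12ss'^2+\tfrac1{16}s''^2,\\
 s_0s_4\equiv\tfrac12s^4-\tfrac78ss'^2+\tfrac1{16}s''^2,\qquad
 s_6\equiv\tfrac58s^4-\tfrac58ss'^2+\tfrac1{32}s''^2 .
\end{gather*}
Hence $s^3\equiv4s_4-2s_0s_2$ and $s^4\equiv4s_6-4s_0s_4+2s_2^2$.
Together with $s=s_0$ and $s^2=s_0s_0$, this gives the four limits.
\end{proof}

\end{document}
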